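\documentclass[a4paper,11pt,reqno]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[hmargin=1in,vmargin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newcommand{\dd}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\V}{\mathcal{V}}
\renewcommand{\labelenumi}{(\textit{\roman{enumi}})}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{\bf Explosions in Age-Dependent Branching Processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

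\begin{document}
\maketitle

\begin{abstract}
Consider a branching population in which the ages at childbirth are the atoms of a point process. Keep each child born at age $r$ with probability $e^{-\lambda r}$, and let $\theta(\lambda)$ be the survival probability of the thinned population. Suppose that the number of children has a finite moment of some positive order. We show that infinitely many births can occur in finite time if and only if $\int^\infty\lambda^{-2}\log(1/\theta(\lambda))\,\dd\lambda<\infty$. For Bellman--Harris processes we remove the moment assumption: explosion occurs if and only if this integral and an explicit series both converge. This solves the explosion problem for every offspring law and every lifetime law. The proofs sample individuals independently, with a probability depending on their birth time, and pull the sample back along the ancestral lineages.
\end{abstract}
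\textbf{Keywords:} Explosion, Bellman--Harris processes, Crump--Mode--Jagers processes, branching random walks, inverse flow, consecutive partitions.

\section*{Introduction}

A branching population is called explosive when, with positive probability, infinitely many individuals are born in a finite time. For Markovian models the phenomenon is well understood. Let $N$ be the number of children of an individual and set $\phi(s)=1-\E[(1-s)^N]$. If lifetimes are exponential, a supercritical process explodes exactly when
\[
\int_0\frac{\dd s}{\phi(s)-s}<\infty,
\]
see Harris \cite[Chapter V]{Har63}. Grey \cite{Gre74b} obtained the corresponding test for continuous-state branching processes.

Our aim is to decide explosion without the Markov property. In a Bellman--Harris process the lifetimes have an arbitrary distribution function $G$, and the \emph{explosion problem} asks for which pairs $(\phi,G)$ the process is explosive. The same question arises for Crump--Mode--Jagers processes, where births occur at the atoms of a general point process. The problem has been studied since the sixties. It has gained further interest because explosion governs weighted distances in scale-free random graphs, see for instance van der Hofstad and Komj\'athy \cite{HK17}. The known results fall into three groups.

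The first group is based on the nonlinear Volterra equation solved by the law of the explosion time. We refer to Sevastyanov \cite{Sev67}, Grey \cite{Gre74a} and Vatutin \cite{Vat87}, and to Gripenberg \cite{Gri81} for the analytic side. When $G$ behaves roughly like a power near $0$, explosion is equivalent to
\begin{equation}\label{eq:vatutin}
\int_0 G^{-1}\Big(\frac{s}{\phi(s)}\Big)\frac{\dd s}{s}<\infty. \tag{V}
\end{equation}

The second group concerns very heavy offspring tails. Amini, Devroye, Griffiths and Olver \cite{ADGO13} assume that $\P(N\ge k^{1+\delta})\ge 1/k$ for some $\delta>0$ and all large $k$. They prove that explosion is then equivalent to the summability of the shortest lifetimes of the successive generations, and that this equivalence can fail for lighter tails. Komj\'athy \cite{Kom16} developed comparison theorems for Crump--Mode--Jagers processes and extended the criterion to several epidemic models. Iyer \cite{Iye24} gave a general sufficient condition.

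The third group deals with the critical situation in which an individual has on average one child at age $0$. Bramson \cite{Bra78} found the criterion for independent ages, under a moment assumption of order larger than two; see also Dekking and Host \cite{DH91}. Alsmeyer, Kolesko, Meiners and Stonner \cite{AKMS} gave sufficient conditions for general point processes, and an integral test for Poisson ones.

Each of these tests has its own hypotheses, and natural examples satisfy none of them. To the best of our knowledge, no criterion covering all pairs $(\phi,G)$ was known.

\bigskip

We obtain one, and present it in terms resembling those of Foucart, Ma and Mallein \cite{FMM18}. For a continuous-state branching population, they follow the ancestral lineages backward in time, and show that explosion amounts to this inverse flow coming down from infinity. To compute with the flow, they sample the population independently. The ancestors of the sample form again an independent sample, whose intensity is transported by the flow, and the sampled individuals are grouped into consecutive blocks of i.i.d.\ sizes. In the supercritical case one intensity is left invariant, that of the prolific individuals.

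In an age-dependent population we let the sampling probability depend on the birth time. Explosion becomes the existence of a sampling profile which vanishes at negative times and does not decrease when it is pulled back by one generation. Exponential profiles give homogeneous samples, one for each rate $\lambda$. The invariant intensity $\theta(\lambda)$ is the survival probability of the population in which a child born at age $r$ is kept with probability $e^{-\lambda r}$. Comparing general profiles with exponential ones leads to the condition
\begin{equation}\label{eq:I}
\int^\infty\frac{\log(1/\theta(\lambda))}{\lambda^2}\,\dd\lambda<\infty. \tag{I}
\end{equation}
We prove two results.
\begin{itemize}
\item[-] Condition \eqref{eq:I} is necessary for the explosion of any Crump--Mode--Jagers process. It is sufficient as soon as $\E[N^\varepsilon]<\infty$ for some $\varepsilon>0$, whatever the dependence between the number of children and their birth times (Theorem \ref{thm:cmj}).
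\item[-] A supercritical Bellman--Harris process, with arbitrary $\phi$ and $G$, explodes if and only if \eqref{eq:I} holds and $\sum_n G^{-1}(s_n)<\infty$, where $(s_n)$ is a backward orbit of $\phi$ tending to $0$ (Theorem \ref{thm:bh}).
\end{itemize}

\bigskip

Several ingredients are classical. The fixed-point equation for the explosion time and the use of test functions appear in \cite{Sev67,Gre74a,Kom16}. The series above is a generating-function version of the one in \cite{ADGO13}, and backward orbits of $\phi$ are the usual norming sequences of Galton--Watson theory, see Seneta \cite{Sen69}. Prolific individuals are studied by Bertoin, Fontbona and Mart\'inez \cite{BFM08}. Legendre transforms are a standard tool for logarithmic integrals such as \eqref{eq:I}, see Koosis \cite{Koo88}. All the facts we need are proved below.

\bigskip

Section \ref{sec:gen} introduces the models. In Section \ref{sec:sampling} we define the inverse flow and the sampled genealogies. Section \ref{sec:test} establishes the integral test, together with bounds on the lower tail of the explosion time. Section \ref{sec:bh} treats all Bellman--Harris processes. In Section \ref{sec:examples} we recover some known criteria and compute thresholds that they do not give.

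\paragraph{Notation.}
We write $\int^\infty f<\infty$, respectively $\int_0 f<\infty$, when $f$ is integrable in a neighbourhood of $\infty$, respectively of $0$. We use the conventions $1/0=\infty$, $1/\infty=0$, $0^0=1$, $\inf\emptyset=\infty$ and $\sup\emptyset=0$. The relation $f\asymp g$ means that $f/g$ stays between two positive constants in the limit considered.

\section{Generalities on age-dependent branching processes}\label{sec:gen}

We first describe the general model and reduce it to the case of finitely many children. We then fix the notation for Bellman--Harris processes.

\subsection{Crump--Mode--Jagers processes}

Let $\xi$ be a point process on $[0,\infty)$ such that $\xi([0,t])<\infty$ a.s.\ for every $t$. Multiple atoms and atoms at $0$ are allowed.

\begin{definition}
The process CMJ$(\xi)$ starts from one ancestor born at time $0$. Each individual $v$ carries an independent copy of $\xi$, whose atoms are the ages at which $v$ has children. We write $\sigma_v$ for the birth time of $v$ and $|v|$ for its generation, and we set
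\[
M_n=\inf_{|v|=n}\sigma_v,\qquad T=\sup_{n\ge0}M_n .
\]
The process is \emph{explosive} if $\P(T<\infty)>0$.
\end{definition}

The individuals born up to time $t$ form a locally finite tree, and $T\le t$ means that this tree meets every generation. By K\H{o}nig's lemma, this is the same as saying that it is infinite, or that it contains an infinite line of descent.

\begin{lemma}\label{lem:trunc}
Let $b>0$. The process CMJ$(\xi)$ is explosive if and only if CMJ$(\xi_{|[0,b]})$ is explosive.
\end{lemma}

\begin{proof}
The second population is contained in the first. Conversely, along an infinite line of descent with bounded birth times, the ages at childbirth are eventually smaller than $b$. Hence on $\{T<\infty\}$, the restricted population issued from some individual explodes. There are countably many possible individuals, and the branching property concludes.
\end{proof}

We therefore assume from now on that $N:=\xi([0,\infty))$ is a.s.\ finite, and we write $\xi=\sum_{i=1}^N\delta_{\xi_i}$. We shall sometimes require that
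\begin{equation}\label{eq:H}
\E[N^\varepsilon]<\infty\quad\text{for some }\varepsilon\in(0,1]. \tag{H}
\end{equation}
Thanks to Lemma \ref{lem:trunc}, a criterion proved under \eqref{eq:H} applies, after restriction, whenever $\E[\xi([0,b])^\varepsilon]<\infty$ for some $b,\varepsilon>0$.

\subsection{Bellman--Harris processes}

We write BH$(\phi,G)$ for the process in which the ages $\xi_i$ are i.i.d.\ with distribution function $G$ on $[0,\infty)$ and independent of $N$, where $\phi(s)=1-\E[(1-s)^N]$. In the usual description, an individual lives for a time with law $G$ and has all its children at its death. The death times in that model are our birth times, shifted by the lifetime of the ancestor. The two models are thus explosive for the same pairs $(\phi,G)$.

For these processes we assume that $1<\E[N]\le\infty$, since otherwise the population dies out or is a single line. Then $\phi$ is continuous, strictly increasing and strictly concave on $[0,1]$. It has a unique fixed point $\rho\in(0,1]$, and $\phi(s)>s$ on $(0,\rho)$. We denote by $\phi^{-1}$ its inverse on $[0,\rho]$, and set
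\[
\hat G(\lambda)=\int e^{-\lambda r}G(\dd r),\quad
G^{-1}(p)=\inf\{r\ge0:G(r)\ge p\},\quad
\hat G^{-1}(p)=\sup\{\lambda>0:\hat G(\lambda)\ge p\}.
\]

\section{The inverse flow and sampled genealogies}\label{sec:sampling}

In this section we work with a forest of independent copies of CMJ$(\xi)$, whose ancestors are labelled $1,2,\dots$. Each generation is ordered lexicographically, so that the descendants of an ancestor are consecutive.

\subsection{The inverse flow started from infinity}

Let $Z_t(k)$ be the number of individuals born up to time $t$ in the first $k$ trees. The process $k\mapsto Z_t(k)$ is an increasing random walk, which may jump to $\infty$. By analogy with \cite[Section 2]{FMM18}, we call inverse flow the family
\[
\hat Z_t(n)=\inf\{k\ge1:Z_t(k)\ge n\},\qquad n\in\N\cup\{\infty\}.
\]
Thus $\hat Z_t(\infty)$ is the label of the first tree which has exploded by time $t$. It is geometric with parameter
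\[
y(t):=\P(T\le t).
\]
The function $y$ is non-decreasing and right-continuous on $\R$, and vanishes on $(-\infty,0)$. The time at which the mean of $\hat Z_t(\infty)$ comes down below $e^x$ is
\[
Q(x):=\inf\{t\ge0:y(t)\ge e^{-x}\},\qquad x>0 .
\]
We have $Q(x)\le t$ if and only if $y(t)\ge e^{-x}$. The process is explosive if and only if $Q(x)<\infty$ for some $x$.

\subsection{Consecutive partitions through sampling}

A \emph{profile} is a measurable function $z:\R\to[0,1]$. It is \emph{causal} if it vanishes on $(-\infty,0)$. We define
\[
\V z(t)=1-\E\Big[\prod_{i=1}^N\big(1-z(t-\xi_i)\big)\Big].
\]
The operator $\V$ is order-preserving, and it maps non-decreasing profiles to non-decreasing profiles. The next lemma is the age-dependent counterpart of \cite[Lemma 4.8]{FMM18}.

\begin{lemma}\label{lem:box}
Fix $n\ge1$, $t\in\R$ and a profile $z$. Given the forest, sample each individual $v$ of generation $n$ independently with probability $z(t-\sigma_v)$.
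\begin{enumerate}
\item The ancestors having a sampled descendant form a Bernoulli process on $\N$ with parameter $p=\V^nz(t)$.
\item If $p>0$, the sampled individuals, grouped by ancestor, form consecutive blocks of i.i.d.\ sizes. The size $B\ge1$ of a block satisfies
\[
\E\big[1-(1-w)^B\big]=\frac{\V^n(wz)(t)}{p},\qquad w\in[0,1].
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Conditioning on the first generation and using induction, we have in a single tree
\[
\E\Big[\prod_{|v|=n}\big(1-z(t-\sigma_v)\big)\Big]=1-\V^nz(t).
\]
The numbers $B_k$ of sampled individuals in the successive trees are i.i.d. The formula above, applied to $wz$, gives $\E[1-(1-w)^{B_k}]=\V^n(wz)(t)$. The case $w=1$ is (\textit{i}). The block sizes are the non-zero terms of $(B_k)$, which gives (\textit{ii}).
\end{proof}

\begin{proposition}\label{prop:comparison}
We have $y=\V y$. Moreover, any causal profile $z$ such that $z\le\V z$ satisfies $z\le y$.
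\end{proposition}

\begin{proof}
Since $N$ is finite, $T=\min_i(\xi_i+T_i)$, where the $T_i$ are independent copies of $T$, independent of $\xi$. This is the identity $y=\V y$. If $z$ is causal, only individuals born up to time $t$ can be sampled in Lemma \ref{lem:box}. Hence $\V^nz(t)\le\P(M_n\le t)$. If in addition $z\le \V z$, then $z(t)\le\V^nz(t)$ for all $n$, and we let $n\to\infty$.
\end{proof}

\subsection{Homogeneous samples}

For $\lambda>0$, keep each child independently with probability $e^{-\lambda\xi_i}$, and let $N_\lambda$ be the number of children kept. Set
\begin{equation}\label{eq:Phi}
\Phi_\lambda(s)=1-\E\big[(1-s)^{N_\lambda}\big]=1-\E\Big[\prod_{i=1}^N\big(1-se^{-\lambda\xi_i}\big)\Big],\qquad s\in[0,1].
\end{equation}
This is the value at time $0$ of the image by $\V$ of the profile $t\mapsto\min(se^{\lambda t},1)$. Let $\theta(\lambda)$ be the largest fixed point of $\Phi_\lambda$ in $[0,1]$. It is the survival probability of the Galton--Watson process with offspring number $N_\lambda$, and it plays the role of the invariant intensity of \cite[Corollary 4.11]{FMM18}. As $\Phi_\lambda$ is concave and continuous, with $\Phi_\lambda(0)=0$ and $\Phi_\lambda(1)\le1$,
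\begin{equation}\label{eq:theta}
\Phi_\lambda(s)\ge s\iff s\le\theta(\lambda).
\end{equation}
In particular $\theta$ is non-increasing. We define, for $x>0$,
\[
\Lambda(x)=\sup\{\lambda>0:\theta(\lambda)\ge e^{-x}\},\qquad
\tau(x)=\int_x^\infty\frac{\dd u}{\Lambda(u)} .
\]
The function $\Lambda$ is non-decreasing. Since $\Phi_\lambda(s)$ is continuous in $\lambda$, \eqref{eq:theta} shows that $\theta(\Lambda(x))\ge e^{-x}$ whenever $0<\Lambda(x)<\infty$. By Lemma \ref{lem:fubini}, condition \eqref{eq:I} holds if and only if $\tau(x)<\infty$ for large $x$.

A sample that is sparser than the invariant one becomes strictly denser when it is pulled back, because some blocks of the invariant sample contain several individuals. We need a lower bound on this gain which is uniform in $\lambda$. Set
\[
p_0=\E\Big[\prod_{i=1}^N(1-e^{-\xi_i})\Big],
\]
so that $p_0>0$ unless $\xi(\{0\})\ge1$ a.s.

\begin{lemma}\label{lem:gain}
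If $\lambda\ge1$ and $0<s\le\theta(\lambda)/2$, then $\Phi_\lambda(s)\ge s+p_0s^2$.
\end{lemma}

\begin{proof}
Write $\theta=\theta(\lambda)$. We apply Lemma \ref{lem:box} with $n=1$, $t=0$ and the profile $\min(\theta e^{\lambda\,\cdot},1)$. Here $p=\theta$, and $B$ is a binomial variable with parameters $(N_\lambda,\theta)$ conditioned to be positive. Take $w=s/\theta$. Since $1-(1-w)^B$ equals $w$ when $B=1$ and is at least $w+w(1-w)$ when $B\ge2$,
\begin{equation}\label{eq:blocks}
\Phi_\lambda(s)=\theta\,\E\big[1-(1-w)^B\big]\ge s+s\,\frac{\theta-s}{\theta}\,\P(B\ge2).
\end{equation}
The identity $\Phi_\lambda(\theta)=\theta$ reads $\E\big[\sum_{k=0}^{N_\lambda-1}(1-\theta)^k\big]=1$. Also $\P(B=1)=\E[N_\lambda(1-\theta)^{N_\lambda-1};N_\lambda\ge1]$. For $0\le k\le N_\lambda-2$ we have
\[
(1-\theta)^k-(1-\theta)^{N_\lambda-1}\ge\theta(1-\theta)^k\ge\theta(1-\theta)^{k+1}.
\]
Summing over $k$ and taking expectations,
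\[
\P(B\ge2)\ge\theta\,\E\Big[\sum_{k=1}^{N_\lambda-1}(1-\theta)^k\Big]=\theta\big(1-\P(N_\lambda\ge1)\big)=\theta\,\P(N_\lambda=0).
\]
Finally $\P(N_\lambda=0)\ge p_0$ for $\lambda\ge1$, and $\theta-s\ge s$. We insert these bounds in \eqref{eq:blocks}.
\end{proof}

\section{An integral test for explosion}\label{sec:test}

We now compare the time $Q$ taken by the inverse flow to come down from infinity with the function $\tau$, which depends on a single generation only.

\begin{theorem}\label{thm:cmj}
Consider a process CMJ$(\xi)$ with $N<\infty$ a.s.
\begin{enumerate}
\item For every $x>0$, we have $Q(x)\ge\tau(x)$. In particular, explosion implies \eqref{eq:I}.
\item Assume \eqref{eq:H}. Then the process is explosive if and only if \eqref{eq:I} holds. In that case, with $C=6/\varepsilon$,
\[
\tau(x)\le Q(x)\le C\,\tau(x/C)\qquad\text{for all large }x.
\]
\end{enumerate}
\end{theorem}

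\begin{remark}
The continuous-state case explains the form of $\tau$. Killing at rate $\lambda$ turns a branching mechanism $\Psi(u)$ into $\Psi(u)+\lambda u$, and the intensity of the prolific individuals is the largest root of this function. For large $x$, the analogue of $\Lambda(x)$ is thus $e^{x}|\Psi(e^{-x})|$, and that of $\tau(x)$ is $\int_0^{e^{-x}}\dd u/|\Psi(u)|$. By \cite[Proposition 2.6]{FMM18}, this is exactly the time at which the inverse flow started from infinity has mean $e^x$.
\end{remark}

\begin{remark}\label{rem:H}
Assumption \eqref{eq:H} cannot be dropped from (\textit{ii}). Let all children be born at age $1$, with $\P(N>k)\sim1/\log k$. Then $M_n\ge n$, so there is no explosion. However $\phi(s)\ge c/\log(1/s)$ for some $c>0$ and all small $s$. Hence $\Phi_\lambda(\lambda^{-2})=\phi(\lambda^{-2}e^{-\lambda})\ge\lambda^{-2}$ for large $\lambda$, and \eqref{eq:I} holds by \eqref{eq:theta}.
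\end{remark}

The proof rests on four lemmas. The first one gives the lower bound. The idea is to touch the profile $y$ from above by an exponential profile.

\begin{lemma}\label{lem:lower}
For every $x>0$, we have $Q(x)\ge\tau(x)$.
\end{lemma}

\begin{proof}
We may assume that $Q(x)<\infty$ and $\Lambda(x)<\infty$. Set $X(\lambda)=\log(1/\theta(\lambda))$ and
\[
h(\lambda)=\inf_{t\ge0}\big\{\lambda t-\log y(t)\big\},\qquad\lambda>0 .
\]
Then $0\le h(\lambda)\le\lambda Q(x)+x$. The function $y$ is upper semicontinuous, being non-decreasing and right-continuous. Therefore the infimum is attained at some $t_\lambda$, and $y(t_\lambda)>0$. By minimality, and since $y$ is causal,
\[
y(t_\lambda-r)\le y(t_\lambda)e^{-\lambda r}\qquad\text{for all }r\ge0 .
\]
Proposition \ref{prop:comparison} and \eqref{eq:Phi} give $y(t_\lambda)=\V y(t_\lambda)\le\Phi_\lambda(y(t_\lambda))$. By \eqref{eq:theta} we get $y(t_\lambda)\le\theta(\lambda)$, that is
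\begin{equation}\label{eq:tangent}
h(\lambda)-\lambda t_\lambda\ge X(\lambda).
\end{equation}
The function $h$ is concave and finite on $(0,\infty)$, hence locally Lipschitz. As $h(\mu)\le h(\lambda)+(\mu-\lambda)t_\lambda$ for all $\mu$, we have $h'(\lambda)=t_\lambda$ wherever $h$ is differentiable. Thus \eqref{eq:tangent} says that
\[
-\frac{\dd}{\dd\lambda}\,\frac{h(\lambda)}{\lambda}\ge\frac{X(\lambda)}{\lambda^2}\qquad\text{for almost every }\lambda .
\]
We integrate over $(\mu,\infty)$ and use $h\ge0$, to obtain
\[
\int_\mu^\infty\frac{X(\lambda)}{\lambda^2}\,\dd\lambda\le\frac{h(\mu)}{\mu}\le Q(x)+\frac x\mu .
\]
In other words $\int_\mu^\infty(X(\lambda)-x)\lambda^{-2}\dd\lambda\le Q(x)$ for every $\mu>0$. Now $X>x$ on $(\Lambda(x),\infty)$ and $X\le x$ on $(0,\Lambda(x))$. Letting $\mu\downarrow\Lambda(x)$ yields $\int_0^\infty(X(\lambda)-x)^+\lambda^{-2}\dd\lambda\le Q(x)$. The left-hand side is $\tau(x)$ by Lemma \ref{lem:fubini}.
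\end{proof}

Before turning to the upper bound, we dispose of instantaneous explosion.

\begin{lemma}\label{lem:instant}
If $\Lambda(x)=\infty$, then $Q(x)=0$. If $\Lambda$ is finite everywhere, then $p_0>0$.
\end{lemma}

\begin{proof}
Let $s=e^{-x}$. If $\Lambda(x)=\infty$, then $\Phi_\lambda(s)\ge s$ for all $\lambda$. Letting $\lambda\to\infty$ gives $1-\E[(1-s)^{\xi(\{0\})}]\ge s$. The causal profile $z=s\mathbf 1_{[0,\infty)}$ then satisfies $z\le\V z$, so $y(0)\ge s$ by Proposition \ref{prop:comparison}. If $p_0=0$, then $N_\lambda\ge1$ a.s.\ for every $\lambda$, so $\theta\equiv1$ and $\Lambda\equiv\infty$.
\end{proof}

We shall construct profiles through their inverses, by prescribing the time spent in each range of intensities. Given $a>0$ and a finite measure $\nu$ on $(a,\infty)$, set
\begin{equation}\label{eq:z}
q(x)=\nu((x,\infty))\quad(x\ge a),\qquad z(t)=\sup\{e^{-x}:x\ge a,\ q(x)\le t\}.
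\end{equation}
The profile $z$ is causal and non-decreasing. Directly from the definition, for $a\le x\le x'$,
\begin{equation}\label{eq:delay}
r\le\nu((x,x'])\ \Longrightarrow\ z(q(x)-r)\ge e^{-x'} .
\end{equation}

\begin{lemma}\label{lem:measure}
If $\V z(q(x))\ge e^{-x}$ for all $x\ge a$, then $Q(x)\le q(x)$ for all $x\ge a$. In particular the process is explosive.
\end{lemma}

\begin{proof}
If $x\ge a$ and $q(x)\le t$, then $\V z(t)\ge\V z(q(x))\ge e^{-x}$. Taking the supremum over such $x$ gives $\V z\ge z$. By Proposition \ref{prop:comparison}, $y(q(x))\ge z(q(x))\ge e^{-x}$.
\end{proof}

The next lemma shows that a suitable density for $\nu$ makes $z$ dominate an exponential profile, up to a small error.

\begin{lemma}\label{lem:slow}
Assume that \eqref{eq:I} holds and that $\Lambda$ is finite everywhere. Fix $K>1$. For all large $a$, the measure
\[
\nu_K(\dd u)=\mathbf 1_{\{u>a\}}\frac{\dd u}{\Lambda(u/(2K))}
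\]
is finite and has the following property. Let $\nu\ge\nu_K$ be a finite measure on $(a,\infty)$, and define $q$ and $z$ by \eqref{eq:z}. For $x\ge a$, put $s=e^{-x}$ and $\lambda=\Lambda(x/2)$. Then
\begin{equation}\label{eq:slow}
\Phi_\lambda(s)\ge s+p_0s^2\qquad\text{and}\qquad z(q(x)-r)\ge se^{-\lambda r}-s^K\quad\text{for all }r\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:I} we have $\Lambda(x)\to\infty$. We take $a\ge2\log2$ so large that $\Lambda(a/2)\ge1$ and that the total mass $2K\tau(a/(2K))$ of $\nu_K$ is finite. For $x\ge a$ we then have $1\le\lambda<\infty$ and $\theta(\lambda)\ge e^{-x/2}\ge2s$. The first inequality follows from Lemma \ref{lem:gain}.

On $(x,Kx]$ the density of $\nu_K$ is at least $1/\lambda$. If $x+\lambda r\le Kx$, it follows that $\nu((x,x+\lambda r])\ge r$, and \eqref{eq:delay} gives $z(q(x)-r)\ge se^{-\lambda r}$. If $x+\lambda r>Kx$, then $se^{-\lambda r}<s^K$ and there is nothing to prove.
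\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cmj}]
Point (\textit{i}) is Lemma \ref{lem:lower}. For (\textit{ii}), assume \eqref{eq:H} and \eqref{eq:I}. By Lemma \ref{lem:instant} we may suppose that $\Lambda$ is finite everywhere and $p_0>0$. We apply Lemma \ref{lem:slow} with $K=3/\varepsilon$ and $\nu=\nu_K$, taking $a$ so large that also $\E[N^\varepsilon]e^{-a}\le p_0$.

If $b_i,c_i\in[0,1]$ satisfy $c_i\ge b_i-\delta$ for $1\le i\le N$, with $\delta\ge 0$, then
\[
\prod_{i=1}^N(1-c_i)-\prod_{i=1}^N(1-b_i)\le\min(1,N\delta)\le(N\delta)^\varepsilon .
\]
Let $x\ge a$. We use this bound with $b_i=se^{-\lambda\xi_i}$, $c_i=z(q(x)-\xi_i)$ and $\delta=s^K$. By \eqref{eq:slow},
\[
\V z(q(x))\ge\Phi_\lambda(s)-\E[N^\varepsilon]s^{3}\ge s+p_0s^2-\E[N^\varepsilon]s^3\ge s .
\]
Lemma \ref{lem:measure} shows that the process is explosive, and that $Q(x)\le q(x)=2K\tau(x/(2K))$ for $x\ge a$.
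\end{proof}

\section{The explosion problem for Bellman--Harris processes}\label{sec:bh}

Without \eqref{eq:H}, a single generation can raise the sampling intensity by so much that the integral test no longer accounts for its duration, as in Remark \ref{rem:H}. For Bellman--Harris processes, we show that one series is enough to account for these durations. In this setting
\[
\V z(t)=\phi\big(G*z(t)\big),\qquad\Phi_\lambda(s)=\phi\big(\hat G(\lambda)s\big),\qquad\text{where }G*z(t)=\int z(t-r)\,G(\dd r).
\]
Hence $\Lambda(\log(1/s))=\hat G^{-1}(\phi^{-1}(s)/s)$ for $s\in(0,\rho)$. Fix $s_0\in(0,\rho)$ and let
\[
s_{n+1}=\phi^{-1}(s_n),\qquad n\ge0 .
\]
By Lemma \ref{lem:box}, sampling generation $n+1$ with probability $s_{n+1}$ induces on generation $n$ a sample of intensity $s_n$.

\begin{theorem}\label{thm:bh}
Let $N$ be any integer-valued random variable with $1<\E[N]\le\infty$, and let $G$ be any distribution function on $[0,\infty)$. The process BH$(\phi,G)$ is explosive if and only if
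\begin{equation}\label{eq:bh}
\int_0\frac{\dd s}{s\,\hat G^{-1}\big(\phi^{-1}(s)/s\big)}<\infty
\qquad\text{and}\qquad
\sum_{n\ge0}G^{-1}(s_n)<\infty .
\end{equation}
\end{theorem}

\begin{remark}
The first condition in \eqref{eq:bh} is \eqref{eq:I}, after the change of variable $s=e^{-x}$ in $\tau$. Neither condition implies the other, see Remark \ref{rem:H} and Section \ref{sec:intermediate}.
\end{remark}

We treat necessity and sufficiency in two lemmas, in which we write
\[
x_n=\log(1/s_n),\qquad r_n=G^{-1}(s_n).
\]
As $\phi(s)/s$ is non-increasing, $s_n/s_{n+1}\ge\phi(s_0)/s_0>1$. Thus $s_n$ decreases to $0$ at least geometrically.

\begin{lemma}\label{lem:series}
If the process is explosive, then $\sum_n r_n<\infty$.
\end{lemma}

\begin{proof}
Choose $k\ge2$ such that $2s_{n+k}\le s_{n+1}$ for all $n$, and $n_0$ such that $Q(x_{n_0})<\infty$. Let $n\ge n_0$ and $t=Q(x_n)$. Then $\phi(G*y(t))=y(t)\ge s_n$, so that $G*y(t)\ge s_{n+1}$. By definition of $G^{-1}$, the law $G$ gives mass at most $s_{n+k}$ to $[0,r_{n+k})$. Therefore
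\[
s_{n+1}\le G*y(t)\le s_{n+k}+y(t-r_{n+k}),
\]
and $y(t-r_{n+k})\ge s_{n+k}$. This means that $r_{n+k}\le Q(x_n)-Q(x_{n+k})$. Summing over $n\ge n_0$, we find $\sum_{n\ge n_0}r_{n+k}\le k\,Q(x_{n_0})$.
\end{proof}

\begin{lemma}\label{lem:sufficient}
If \eqref{eq:I} holds and $\sum_nr_n<\infty$, then the process is explosive.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:instant} we may suppose that $\Lambda$ is finite everywhere and $p_0>0$. For $x\ge x_0$, set
\[
\chi(x)=-\log\phi^{-1}(e^{-x}).
\]
The function $\chi$ is increasing, and $\chi(x_n)=x_{n+1}$. Take $a\ge x_0$ large enough for Lemma \ref{lem:slow} to apply with $K=6$, and such that $(1-s^3)(1+p_0s)\ge1$ for all $s\le e^{-a}$. Let $\nu$ be the restriction to $(a,\infty)$ of
\[
\nu_6+\sum_{n\ge0}r_n\big(\delta_{x_{n+1}/2}+\delta_{x_{n+1}}\big).
\]
This measure is finite by our two assumptions. Define $q$ and $z$ by \eqref{eq:z}. Fix $x\ge a$ and put $s=e^{-x}$. By Lemma \ref{lem:measure}, it is enough to show that $\phi(G*z(q(x)))\ge s$. We distinguish two cases, according to the effect of one generation on the intensity.

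\smallskip
\emph{Case 1: $\chi(x)<3x$.} Let $\lambda=\Lambda(x/2)$. By \eqref{eq:slow} we have $\phi(\hat G(\lambda)s)\ge s$, whence $\hat G(\lambda)s\ge e^{-\chi(x)}>s^3$. Integrating the second inequality of \eqref{eq:slow} against $G$,
\[
G*z(q(x))\ge\hat G(\lambda)s-s^6\ge(1-s^3)\,\hat G(\lambda)s .
\]
Since $\phi$ is concave and $\phi(0)=0$, we conclude that
\[
\phi\big(G*z(q(x))\big)\ge(1-s^3)\Phi_\lambda(s)\ge(1-s^3)(s+p_0s^2)\ge s .
\]

\smallskip
\emph{Case 2: $\chi(x)\ge3x$.} Let $n$ be such that $x_n\le x<x_{n+1}$, so that $\chi(x)\ge x_{n+1}$. We claim that the interval $(x,\chi(x)-x]$ contains $x_{n+1}/2$ or $x_{n+1}$. Indeed, if $x<x_{n+1}/2$, then $\chi(x)-x\ge x_{n+1}-x>x_{n+1}/2$. If $x\ge x_{n+1}/2$, then $x<x_{n+1}\le2x\le\chi(x)-x$.

This interval therefore has $\nu$-measure at least $r_n$. By \eqref{eq:delay}, we get $z(q(x)-r)\ge e^{x-\chi(x)}$ for all $r\le r_n$. As $G(r_n)\ge s_n\ge e^{-x}$,
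\[
G*z(q(x))\ge G(r_n)\,e^{x-\chi(x)}\ge e^{-\chi(x)}=\phi^{-1}(s),
\]
which is the required inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bh}]
The two conditions are necessary by Theorem \ref{thm:cmj}(\textit{i}) and Lemma \ref{lem:series}. Together they are sufficient by Lemma \ref{lem:sufficient}.
\end{proof}

\section{Examples}\label{sec:examples}

We first put the test in a form close to the Markovian one. We then consider offspring laws whose mean is barely infinite, and populations with critical reproduction at age $0$.

\subsection{Malthusian parameters}

For a process BH$(\phi,G)$ and $s\in(0,\rho)$, set
\[
\alpha(s)=\hat G^{-1}\big(s/\phi(s)\big).
\]
This is the Malthusian parameter of a population with lifetime law $G$ and mean offspring number $\phi(s)/s$.

\begin{corollary}\label{cor:malthus}
Under \eqref{eq:H}, the process BH$(\phi,G)$ is explosive if and only if
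\[
\int_0\frac{\dd s}{s\,\alpha(s)}<\infty .
\]
\end{corollary}

\begin{proof}
Let $\eta(\lambda)=\hat G(\lambda)\theta(\lambda)$, so that $\theta=\phi(\eta)$ and $\eta=\hat G\phi(\eta)$. By concavity, $\hat G(\lambda)\phi(s)\ge s$ for $s\le\eta(\lambda)$. Conversely, if $\hat G(\lambda)\phi(s)\ge s$, then $\Phi_\lambda(\phi(s))\ge\phi(s)$. By \eqref{eq:theta} we get $\phi(s)\le\theta(\lambda)$, and so $s\le\eta(\lambda)$. Hence $\alpha(s)=\sup\{\lambda>0:\eta(\lambda)\ge s\}$. By Lemma \ref{lem:fubini}, the condition of the statement is equivalent to
\begin{equation}\label{eq:eta}
\int^\infty\frac{\log(1/\eta(\lambda))}{\lambda^2}\,\dd\lambda<\infty .
\end{equation}
Under \eqref{eq:H} we have $\eta\le\theta=\phi(\eta)\le\E[N^\varepsilon]\eta^\varepsilon$, so \eqref{eq:eta} is equivalent to \eqref{eq:I}.
\end{proof}

For exponential lifetimes of mean one, \eqref{eq:H} is not needed. Indeed $\eta=\theta/(1+\lambda)$, so \eqref{eq:eta} is again equivalent to \eqref{eq:I}, and the series in \eqref{eq:bh} always converges. Since $\alpha(s)=\phi(s)/s-1$, we recover the classical test recalled in the introduction.

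Suppose next that $G(0)=0$ and that $s^{b}\le\phi(s)\le s^{b'}$ for small $s$, with $0<b'\le b<1$. Then \eqref{eq:H} holds, because $\P(N\ge1/s)\le\phi(s)/(1-e^{-1})$. The relation $\hat G=\eta/\phi(\eta)$ gives $\log(1/\eta)\asymp\log(1/\hat G)$. By Lemma \ref{lem:loglog}, explosion is equivalent to $\sum_nG^{-1}(e^{-2^n})<\infty$. This is the known criterion for power laws \cite{ADGO13,Kom16}.

\subsection{Barely infinite means and flat lifetime laws}\label{sec:intermediate}

Let $\gamma\in(0,1)$ and $\beta>0$, and take
\[
\P(N>k)\sim\frac{\exp((\log k)^\gamma)}{k},\qquad G(t)=\exp(-t^{-\beta}).
\]
The tail of $N$ is too light for \cite{ADGO13}, and $G$ is flatter than any power at $0$.

\begin{proposition}
This process is explosive if and only if $\gamma>\beta/(1+\beta)$.
\end{proposition}

\begin{proof}
Assumption \eqref{eq:H} holds. From $\phi(s)/s=\sum_{k\ge0}\P(N>k)(1-s)^k$ we get $\log(\phi(s)/s)\asymp(\log(1/s))^\gamma$. The bounds $G(t)e^{-\lambda t}\le\hat G(\lambda)\le G(t)+e^{-\lambda t}$, at $t=\lambda^{-1/(1+\beta)}$, give $\log(1/\hat G(\lambda))\asymp\lambda^{\beta/(1+\beta)}$. Hence $\alpha(s)\asymp(\log(1/s))^{\gamma(1+\beta)/\beta}$, and Corollary \ref{cor:malthus} applies.
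\end{proof}

For $\beta=1$ the threshold is $\gamma=1/2$, and neither of the earlier tests detects it. The integral \eqref{eq:vatutin} diverges for every $\gamma\in(0,1)$. On the other hand $x_n\asymp n^{1/(1-\gamma)}$ and $r_n=1/x_n$, so the series in \eqref{eq:bh} converges for every $\gamma\in(0,1)$.

\subsection{Critical reproduction at age zero}

Consider a process CMJ$(\xi)$ such that $\E[\xi(\{0\})]=1$, $\P(\xi(\{0\})=1)<1$ and $\E[N]<\infty$. Then \eqref{eq:H} holds, so Theorem \ref{thm:cmj} decides explosion with no further assumption. With a slightly higher moment, the answer depends only on the intensity measure $\mu$ of $\xi$ on $(0,\infty)$, which we suppose non-zero.

\begin{proposition}\label{prop:critical}
If in addition $\E[N^{1+\delta}]<\infty$ for some $\delta\in(0,1]$, the process is explosive if and only if
\begin{equation}\label{eq:bramson}
\sum^{\infty}_{n=n_0}\inf\big\{r>0:\mu((0,r])\ge e^{-2^n}\big\}<\infty\quad\text{for some }n_0 .
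\end{equation}
\end{proposition}

\begin{proof}
Let $\hat\mu$ be the Laplace transform of $\mu$. We have $\E[N_\lambda]=1+\hat\mu(\lambda)>1$, so $\theta=\theta(\lambda)>0$ and $\sum_{k\ge0}\P(N_\lambda>k)(1-\theta)^k=1$. Therefore
\[
\hat\mu(\lambda)=\sum_{k\ge1}\P(N_\lambda>k)\big(1-(1-\theta)^k\big).
\]
Since $\xi(\{0\})\le N_\lambda\le N$ and $1-(1-\theta)^k\le(k\theta)^\delta$, this gives
\[
\P(\xi(\{0\})\ge2)\,\theta\le\hat\mu(\lambda)\le\theta^\delta\sum_{k\ge1}k^\delta\,\P(N>k).
\]
Both constants are positive and finite. Thus \eqref{eq:I} is equivalent to $\int^\infty\lambda^{-2}\log(1/\hat\mu(\lambda))\,\dd\lambda<\infty$, and we apply Lemma \ref{lem:loglog}.
\end{proof}

Proposition \ref{prop:critical} extends Bramson's criterion \cite{Bra78} to arbitrary dependence between the ages, and it includes the Poisson processes considered in \cite{AKMS}. Without the extra moment, \eqref{eq:bramson} is no longer the right test. Take BH$(\phi,G)$ with $m=\E[N]$ and, for some $b,\beta>0$,
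\[
\P(N>k)\sim\frac{1}{k(\log k)^{1+b}},\qquad G(0)=\frac1m,\qquad G(t)-G(0)\asymp t^\beta .
\]
Then $m-\phi(s)/s\asymp(\log(1/s))^{-b}$ and $\hat G(\lambda)-1/m\asymp\lambda^{-\beta}$, so that $\alpha(s)\asymp(\log(1/s))^{b/\beta}$. By Corollary \ref{cor:malthus}, the process explodes if and only if $\beta<b$. Yet \eqref{eq:bramson} holds for all $b$ and $\beta$.

\bigskip

One class of processes is not settled here. It consists of the Crump--Mode--Jagers processes which are not of Bellman--Harris type and for which $\E[\xi([0,b])^\varepsilon]=\infty$ for all $b,\varepsilon>0$. For them we only prove that \eqref{eq:I} is necessary. It would be interesting to know what replaces the series of Theorem \ref{thm:bh} when the very large families have their own birth schedule.

\appendix

\section{Intermediary results}

We collect two elementary facts on logarithmic integrals.

\begin{lemma}\label{lem:fubini}
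Let $X:(0,\infty)\to[0,\infty]$ be non-decreasing, and set $L(u)=\sup\{\lambda>0:X(\lambda)\le u\}$. For every $x\ge0$,
\[
\int_0^\infty\frac{(X(\lambda)-x)^+}{\lambda^2}\,\dd\lambda=\int_x^\infty\frac{\dd u}{L(u)},
\qquad
\int_1^\infty\frac{X(\lambda)}{\lambda^2}\,\dd\lambda=\int_0^\infty\frac{\dd u}{\max(L(u),1)} .
\]
In particular, $\int^\infty X(\lambda)\lambda^{-2}\dd\lambda<\infty$ if and only if $\int^\infty\dd u/L(u)<\infty$.
\end{lemma}

\begin{proof}
We have $X(\lambda)>u$ for $\lambda>L(u)$, and $X(\lambda)\le u$ for $\lambda<L(u)$. Both identities follow from Tonelli's theorem, after writing $(X(\lambda)-x)^+=\int_x^\infty\mathbf 1_{\{X(\lambda)>u\}}\dd u$. For the last claim, note that $L$ is non-decreasing, so that either condition forces $L(u)\ge1$ for large $u$.
\end{proof}

\begin{lemma}\label{lem:loglog}
Let $\mu$ be a non-zero finite measure on $[0,\infty)$ with Laplace transform $\hat\mu$. For $n$ large, let $u_n=\inf\{r\ge0:\mu([0,r])\ge e^{-2^n}\}$. Then
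\[
\int^\infty\frac{\log(1/\hat\mu(\lambda))}{\lambda^2}\,\dd\lambda<\infty\iff\sum_n u_n<\infty .
\]
\end{lemma}

\begin{proof}
Multiplying $\mu$ by a constant adds a constant to $\log\hat\mu$, and replaces $u_n$ by a number between $u_{n+1}$ and $u_{n-1}$ for large $n$. So we may assume that $\mu$ is a probability measure. If $\mu(\{0\})>0$, both conditions hold. Otherwise $u_n>0$, and
\[
e^{-2^n-\lambda u_n}\le\hat\mu(\lambda)\le e^{-2^n}+e^{-\lambda u_n}.
\]
Let $L$ be associated with $X=\log(1/\hat\mu)$ as in Lemma \ref{lem:fubini}. Taking $\lambda=2^n/u_n$ gives $L(2^{n-1})\le2^n/u_n\le L(2^{n+1})$ for $n\ge1$. Thus $\sum_n u_n$ converges if and only if $\sum_n2^n/L(2^n)$ does. As $L$ is monotone, this is equivalent to $\int^\infty\dd u/L(u)<\infty$, and Lemma \ref{lem:fubini} concludes.
\end{proof}

\end{document}
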